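\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ri}{\mathrm i}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\title{The Partition Function of the Three-Dimensional Zamolodchikov Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

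\begin{document}
\begin{abstract}
We prove Baxter's formula for the partition function per site of the three-dimensional Zamolodchikov model, and its analogue for every finite number of layers. The proof starts from the matrix star--triangle relations and requires neither positive weights nor assumptions of analyticity.
\end{abstract}
\maketitle

\section{Introduction}

The tetrahedron equation is the three-dimensional counterpart of the Yang--Baxter equation (YBE). Its first non-trivial solution was proposed by Zamolodchikov~\cite{Z} and verified by Baxter~\cite{B83}. It defines a two-state lattice model with commuting transfer matrices, whose weights depend on a spherical triangle. Baxter~\cite{B84,B86} then obtained a closed formula for the partition function per site. This formula, together with its $N$-state extension by Bazhanov and Baxter~\cite{BB93}, is the basic example of an exact solution of an interacting lattice model in three dimensions.

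Like other calculations related to the inversion relation method~\cite{S}, Baxter's derivation rests on assumptions about the dominant eigenvalue of the transfer matrix; see~\cite{B03} for a discussion of the method. In two dimensions, such assumptions can sometimes be justified by combining the Bethe ansatz with the Perron--Frobenius theorem, as has been done for the six-vertex model~\cite{DKKMT}. The weights of the Zamolodchikov model are not positive, so it is not even clear which eigenvalue dominates. The two-layer model is a critical free-fermion model, and the three-layer model was studied by Boos and Mangazeev~\cite{BM} with a nested Bethe ansatz. We know of no proof of Baxter's result, either in the three-dimensional limit or for any number $n\ge3$ of layers.

Bazhanov and Baxter~\cite{BB92} showed that the $n$-layer Zamolodchikov model is a degenerate case of the $\mathfrak{sl}_n$ chiral Potts model~\cite{BKMS,DJMM}, up to normalization and a change of boundary conditions in the third direction. We use this formulation throughout. For $n\ge3$ its integrability was traditionally expressed by a star--star relation, no star--triangle relation being known~\cite{B97}. Recently, Kashaev~\cite{K} introduced the matrix star--triangle relations (MSTR) and showed that the $\mathfrak{sl}_n$ chiral Potts weights satisfy them.

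In this work, we prove Baxter's formula. For every number of layers and all values of the parameters, we bound the largest partition function of a finite box from above and from below, with errors of the order of its surface. We also treat periodic boundary conditions. The upper bound comes from the maximum principle. For the lower bound, we enlarge the lattice one column at a time. Each new column is inserted at a complex rapidity for which it decouples, and is then moved to its physical position. During this motion, we control the smallest winding of an eigenvalue of the transfer matrix.

The factorization of the eigenvalues that we use goes back to~\cite{B86}, and the decoupling of a pair of lines is the usual inversion relation. Lemma~\ref{lem:inv} is an asymptotic inversion identity in the spirit of Pearce~\cite{P}, and its proof borrows the notion of a forgetful channel from Kretschmann and Werner~\cite{KW}. Our argument needs a unitarity property of the two-state weights, and it does not cover the $N$-state models with $N>2$.

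\section{Definition of the model and main results}
Fix $n\ge2$, and put
\[
G=(\Z/2\Z)^n/\langle(1,\dots,1)\rangle,\qquad M=|G|=2^{n-1}.
\]
The components of $x\in G$ are indexed by the \emph{layers} $i\in\Z/n\Z$. Define
\[
\chi(x,y)=(-1)^{\sum_i(x_{i-1}+x_i)y_i},\qquad k(x)=\tfrac12\#\{i\mid x_{i-1}\ne x_i\}.
\]
Then $\chi$ is a non-degenerate bicharacter and $\chi(x,x)=(-1)^{k(x)}$. The edge weights are
\begin{equation}\label{eq:W}
W_{x,y}(\rho)=\chi(x,x+y)\,t(\rho)^{k(x+y)},\qquad t(\rho)=\frac{1-\rho}{1+\rho}.
\end{equation}
They are the weights of~\cite{K} for $N=2$, with all moduli matrices equal to the identity. After a choice of $\sqrt t$, the weight~\eqref{eq:W} is a product over $i$ of factors depending only on $x_{i-1},x_i,y_{i-1},y_i$. Thus it describes a local interaction of Ising spins in three dimensions.

Let $\cS=\{s\in\C\mid 0<\arg s<\pi/2\}$. Fix $r>0$ and put
\begin{equation}\label{eq:w}
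w_s(a,a';x)=W_{a',x}(s/r)\,W_{a,x}(-\ri rs),\qquad a,a',x\in G.
\end{equation}
These weights are bounded by $1$ on the closure of $\cS$, and they do not vanish in $\cS$.

\begin{definition}
Let $s,s'\in\cS$. Consider a rectangle of $L\times m$ unit squares with a spin in $G$ on each edge. A square with spins $a,a',x,x'$ on its left, right, lower and upper sides has the weight
\begin{equation}\label{eq:plaq}
\overline{w_{s'}(a,a';x')}\,w_s(a,a';x).
\end{equation}
Let $Z^\tau_{L,m}$ be the partition function with the boundary spins fixed to $\tau$, and put $Z^{\max}_{L,m}=\max_\tau|Z^\tau_{L,m}|$. With periodic boundary conditions, the partition function is
\[
Z^{\rm per}_{L,m}=\tr\big(T_L(s')^*T_L(s)\big)^m,\qquad
T_L(s)_{\mathbf a,\mathbf x}=\prod_{j\in\Z/L\Z}w_s(a_j,a_{j+1};x_j).
\]
The \emph{transfer matrix} is $T_L(s')^*T_L(s)$, and the number of \emph{sites} is $nLm$.\hfill$\diamond$
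\end{definition}

For $\rho\in\cS$, define
\begin{equation}\label{eq:h}
h_n(\rho)=\frac2\pi\int_0^\infty\frac{v\,\im\rho^2}{|v^2-\rho^2|^2}\,\log\frac{1+v^n}{(1+v)^n}\,dv.
\end{equation}
This is the bounded harmonic function on $\cS$ that equals $\log\big((1+\rho^n)/(1+\rho)^n\big)$ on $\R_{>0}$ and vanishes on $\ri\R_{>0}$. Put
\begin{equation}\label{eq:f}
f(s)=\tfrac12\big(\log M+h_n(s/r)+h_n(\ri r\bar s)\big),\qquad \kappa=e^{f(s)+f(s')}.
\end{equation}

\begin{theorem}\label{thm:n}
Let $n\ge2$, $r>0$ and $s,s'\in\cS$.
\begin{enumerate}[label=\rm(\roman*)]
\item For all $L,m\ge1$,
\begin{equation}\label{eq:main}
M^{-L-m}\,\kappa^{Lm}\le Z^{\max}_{L,m}\le\kappa^{Lm}.
\end{equation}
\item If $s'=s$, then $|\log Z^{\rm per}_{L,m}-Lm\log\kappa|\le Cn(L+m)$ for all $L\ge2$ and $m\ge1$, where $C$ depends only on $r$ and $s$.
\item Suppose that $(s,\bar s')$ lies outside a certain algebraic curve, which depends on $n$ and $r$. Then there is $c>0$ such that, for all $L\ge2$, the spectral radius of the transfer matrix lies between $c\kappa^L$ and $M\kappa^L$.
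\end{enumerate}
\end{theorem}

We now pass to the parametrization by a spherical triangle. Let $\alpha_1,\alpha_2,\alpha_3$ be its angles, and let $\theta_1,\theta_2$ be the sides opposite to $\alpha_1,\alpha_2$. Put
\begin{equation}\label{eq:sph}
r^2=\tan\frac{\theta_2}2,\qquad s^2=e^{\ri\alpha_3}\tan\frac{\theta_1}2,\qquad s'=\frac{\ri}{s}.
\end{equation}
Define
\[
\beta_0=\frac{\alpha_1+\alpha_2+\alpha_3-\pi}2,\qquad \beta_j=\alpha_j-\beta_0\quad(1\le j\le3),\qquad
g(\beta)=\int_0^\beta\big(x\cot x-\log(2\sin x)\big)dx .
\]

\begin{theorem}[Baxter's formula]\label{thm:3d}
For the parameters~\eqref{eq:sph}, as $n,L,m\to\infty$ in any manner,
\begin{equation}\label{eq:baxter}
\frac{\log Z^{\max}_{L,m}}{nLm}\longrightarrow
\frac1{2\pi}\sum_{j=0}^3g(\beta_j)+\frac12\log\frac{2\,|t(s/r)\,t(-\ri rs)|}{\sin\alpha_3}.
\end{equation}
If $\alpha_3=\theta_1=\pi/2$, the same holds for $Z^{\rm per}_{L,m}$.
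\end{theorem}

\begin{remark}
The last term in~\eqref{eq:baxter} is elementary and reflects our normalization of the weights. The first term is symmetric in the three directions of the lattice, although the definition of the model singles out one of them.\hfill$\diamond$
\end{remark}

\begin{remark}
Since the weights are not positive, cancellations may occur for particular boundary conditions. This is the reason for taking the maximum over $\tau$. For $s'\ne s$, our periodic result concerns the spectral radius, which equals $\limsup_m|Z^{\rm per}_{L,m}|^{1/m}$. The exceptional curve in~(iii) contains only a null set of the parameters~\eqref{eq:sph}.\hfill$\diamond$
\end{remark}

\begin{example}
The isotropic model corresponds to a triangle with three right angles, so that $r=1$ and $s=s'=e^{\pi\ri/4}$. For $n=2$ the phases cancel, and we obtain the critical Ising model. In three dimensions, $\beta_j=\pi/4$ for all $j$, and Theorem~\ref{thm:3d} gives
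\[
\lim\big(Z^{\rm per}_{L,m}\big)^{1/nLm}=2^{3/4}(\sqrt2-1)\,e^{2\mathsf G/\pi}=1.2480\ldots,
\]
where $\mathsf G$ is Catalan's constant.\hfill$\diamond$
\end{example}

\section{Transfer matrices}
Let $E=\C^G$, with the orthonormal basis $|x\rangle$. All norms of operators are operator norms.

\subsection{The MSTR and inversion relations}
Let $\mathcal A$ be the algebra with basis $b_x$, $x\in G$, and product $b_xb_y=\chi(x,y)b_{x+y}$. Put
\[
V_y(\rho)=\sum_{x\in G}\chi(x,y)\,t(\rho)^{k(x)}\,b_x .
\]
For $\rho\ne\pm1$, these elements form a basis of $\mathcal A$.

\begin{lemma}[{cf.~\cite[Section 3]{K}}]\label{lem:mstr}
For all $x,y\in G$,
\begin{equation}\label{eq:mstr}
\sum_{z\in G}W_{x,z}(\rho)\,V_z(\rho\rho')\,W_{z,y}(\rho')=V_x(\rho')\,W_{x,y}(\rho\rho')\,V_y(\rho).
\end{equation}
\end{lemma}
This is a degenerate case of Kashaev's solution of the MSTR. A direct proof is given in Appendix~\ref{app}.

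From~\eqref{eq:W} we read off that
\begin{equation}\label{eq:sym}
W(1)=1,\quad W(\rho)^{\mathsf T}=W(1/\rho),\quad \overline{W(\rho)}=W(\bar\rho),\quad W_{x,y}(-\rho)=W_{x,y}(\rho)^{-1}.
\end{equation}
For $\rho'=1/\rho$, equation~\eqref{eq:mstr} shows that $W(\rho)W(1/\rho)$ is diagonal. Its diagonal entries are $\sum_k\binom n{2k}t^{2k}$, so that
\begin{equation}\label{eq:K}
W(\rho)W(1/\rho)=K(\rho),\qquad K(\rho)=M\,\frac{1+\rho^n}{(1+\rho)^n}.
\end{equation}
Thus $W(\rho)$ is $K(\rho)^{1/2}$ times a unitary matrix for $\rho\in[0,\infty]$. For $\rho\in\ri\R$, all its entries have modulus one.

\subsection{The upper bound}
Let $T_L^{a,a'}(s)\colon E^{\otimes L}\to E^{\otimes(L-1)}$ be the matrix with entries $\prod_{j=1}^Lw_s(a_j,a_{j+1};x_j)$, where $a_1=a$ and $a_{L+1}=a'$ are fixed.

\begin{lemma}\label{lem:up}
For $s\ne0$ in the closure of $\cS$, we have $\|T^{a,a'}_L(s)\|\le e^{Lf(s)}$ and $\|T_L(s)\|\le M^{1/2}e^{Lf(s)}$.
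\end{lemma}
\begin{proof}
Let $s>0$, and fix only $a_1$. The resulting map $(x_1,\dots,x_L)\mapsto(a_2,\dots,a_{L+1})$ is obtained by performing the following two operations for $j=1,\dots,L$. We multiply by the phase $W_{a_j,x_j}(-\ri rs)$, and then apply $W(s/r)$ to the $j$-th factor, which turns $x_j$ into $a_{j+1}$. Hence this map is $K(s/r)^{L/2}=e^{Lf(s)}$ times a unitary, and $T_L^{a,a'}(s)$ is a submatrix of it.

For $s\in\ri\R_{>0}$, we fix $a_{L+1}$ and proceed from right to left. The factor is now $K(-\ri rs)^{L/2}=e^{Lf(s)}$. The function $\log\|T_L^{a,a'}(s)\|-Lf(s)$ is subharmonic and bounded above in $\cS$, so the first bound follows from the maximum principle. The second holds because $T_L(s)$ is a column of the $M$ blocks $T_L^{a,a}(s)$.
\end{proof}

\subsection{Commutation relations}
Attach a pair of rapidities $P_j=(d_j,s_j)$ to each factor of a tensor power of $E$. Let $W_j(\rho)$ be $W(\rho)$ acting on the $j$-th factor, and let $D_j(\rho)$ be the diagonal operator with entries $W_{x_j,x_{j+1}}(\rho)$. Define
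\begin{align*}
A_j&=D_j(s_{j+1}/d_{j+1})\,W_{j+1}(s_j/s_{j+1})\,D_j(s_j/d_{j+1})^{-1},\\
B_j&=D_j(s_j/d_j)\,W_j(d_j/d_{j+1})^{\mathsf T}\,D_j(s_j/d_{j+1})^{-1}.
\end{align*}
By convention, $A_j$ also exchanges $s_j$ with $s_{j+1}$, and $B_j$ exchanges $d_j$ with $d_{j+1}$. In a product, each operator is evaluated at the rapidities produced by the operators to its right. The inner diagonal factors then cancel in both $A_1B_1$ and $B_1A_1$, and each product equals
\begin{equation}\label{eq:R}
R(P_1,P_2)=D_1(s_2/d_1)\,\big(W(d_1/d_2)^{\mathsf T}\otimes W(s_1/s_2)\big)\,D_1(s_1/d_2)^{-1}.
\end{equation}
Explicitly,
\begin{equation}\label{eq:Rel}
\langle x',a'|R(P_1,P_2)|a,x\rangle=W_{x',a'}(s_2/d_1)\,W_{a,x'}(d_1/d_2)\,W_{a',x}(s_1/s_2)\,W_{a,x}(-s_1/d_2).
\end{equation}
By~\eqref{eq:sym}, this is the weight~\eqref{eq:plaq} when $P_1=(\bar s',s)$ and $P_2=Q_0:=(-\ri/r,\,r)$.

Consider a row with rapidities $P$, crossing columns with rapidities $Q_1,\dots,Q_L$. Let $R_{0j}$ be $R(P,Q_j)$ followed by the flip, acting on the space $E_0$ of the row and the space $E_j$ of the $j$-th column. Put
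\[
\cM_L(P)=R_{0L}\cdots R_{01},\qquad \T(P)=\tr_0\cM_L(P).
\]
If all $Q_j$ equal $Q_0$, then $\T(\bar s',s)=T_L(s')^*T_L(s)$.

\begin{proposition}\label{prop:comm}
The matrix $R$ satisfies the YBE, and for arbitrary columns
\begin{equation}\label{eq:comm}
\T(d_1,s_1)\T(d_2,s_2)=\T(d_1,s_2)\T(d_2,s_1)=\T(d_2,s_2)\T(d_1,s_1).
\end{equation}
\end{proposition}
\begin{proof}
It suffices to consider generic rapidities. We may identify the $j$-th factor $E$ with $\mathcal A$ by $|y\rangle\mapsto V_y(s_j/d_j)$, always using the current rapidities. Then~\eqref{eq:mstr} has two readings:
\begin{itemize}
\item $A_j$ multiplies the $(j+1)$-st factor on the left by $V_{x_j}(s_j/s_{j+1})$;
\item $B_j$ multiplies the $j$-th factor on the right by $V_{x_{j+1}}(d_j/d_{j+1})$.
\end{itemize}
Hence $A_j$ commutes with $B_{j+1}$. It commutes with $B_j$ by~\eqref{eq:R}. It also commutes with every other $B_l$, since neither operator changes a spin or a rapidity on which the other depends.

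Now identify the third factor with $\mathcal A$, and conjugate by $D_1(s_1/d_2)^{-1}$, again at the current rapidities. Then $A_1$ becomes $W_2(s_1/s_2)$, and $A_2$ becomes left multiplication by $V_{x_2}(s_2/s_3)$. The relation $A_1A_2A_1=A_2A_1A_2$ turns into~\eqref{eq:mstr} with $\rho=s_2/s_3$ and $\rho'=s_1/s_2$.

Similarly, identify the first factor with $\mathcal A$ and conjugate by $D_2(s_2/d_3)^{-1}$. Then $B_1$ and $B_2$ act on row vectors over $\mathcal A$ by right multiplication by the diagonal matrix $V(d_1/d_2)$ and by $W(d_2/d_3)$. The relation $B_1B_2B_1=B_2B_1B_2$ turns into~\eqref{eq:mstr} with $\rho=d_2/d_3$ and $\rho'=d_1/d_2$.

With $R_j=A_jB_j$, these relations give
\[
R_1R_2A_1=A_2R_1R_2,\qquad R_1R_2B_1=B_2R_1R_2,\qquad R_1R_2R_1=R_2R_1R_2.
\]
The last identity is the YBE. The first two allow us to move $A$ or $B$, acting on two adjacent rows, through all the columns. Since $A$ and $B$ are generically invertible, taking the trace gives~\eqref{eq:comm}.
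\end{proof}

Define the \emph{unitary locus}
\[
\cU=\{(d,s)\mid d\in-\ri\R_{>0},\ s\in\R_{>0}\}.
\]
It contains $Q_0$. For $P_1,P_2\in\cU$, the matrix~\eqref{eq:R} is $\big(K(d_1/d_2)K(s_1/s_2)\big)^{1/2}$ times a unitary, and $R(P_1,P_1)=1$. If all columns lie in $\cU$, then~\eqref{eq:sym} and~\eqref{eq:Rel} give $\T(d,s)^*=\T(\bar s,\bar d)$. In this case, by~\eqref{eq:comm}, all the matrices $\T(P)$ are diagonal in a common orthonormal basis.

\subsection{An asymptotic inversion identity}
\begin{lemma}\label{lem:inv}
Let all $L$ columns have rapidities $Q_0$, and let $\mathcal K\subset\cU$ be compact. There are a neighbourhood $\mathcal N\subset\C^2$ of $\mathcal K$ and constants $C$ and $c<1$ with the following property. If $P\in\mathcal N$, and $X$ is an invertible operator on the tensor product of $E_0$ with the space of one extra column, then $\cM=\cM_L(P)X$ satisfies
\[
\big\|(\tr_0\cM)(\tr_0\cM^{-1})-1\big\|\le Cc^L\,\|X\|\,\|X^{-1}\|.
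\]
\end{lemma}
\begin{proof}
Let $\mathbb E=M^{-1}\tr_0$ be the conditional expectation onto the operators acting trivially on $E_0$, and put $\pi=1-\mathbb E$. For a row $P$ crossing $L$ columns $Q$, define
\[
\epsilon_L(P,Q)=\sup\big\|\pi(\cM_LF\cM_L^{-1})\big\|.
\]
Here $F$ runs over the operators of norm at most one that act on $E_0$ and on arbitrary spectator spaces, but not on these $L$ columns. This is the completely bounded norm of a map between fixed matrix algebras, so it is continuous in $P$ and $Q$. An operator that has become trivial on $E_0$ is not affected by later columns. Hence
\begin{equation}\label{eq:submult}
\epsilon_{L+L'}\le\epsilon_L\epsilon_{L'}.
\end{equation}

For $P,Q\in\cU$, write $P\prec Q$ if $\epsilon_L(P,Q)<1$ for some $L$, or equivalently if $\epsilon_L(P,Q)\to0$. When $P=Q$, the operator $R_{01}$ is the flip and $\epsilon_1=0$. Thus $P\prec Q$ for all pairs near the diagonal.

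We show that $\prec$ is transitive. Suppose $P\prec Q\prec Q'$. Take a line $0$ with rapidities $P$, a block $I$ of $l$ lines with rapidities $Q$, and a block $J$ of $ll'$ lines with rapidities $Q'$. Denote by $\cM_{0I}$, $\cM_{0J}$, $\cM_{IJ}$ the products of $R$-matrices describing their crossings, normalized to be unitary. The YBE gives
\begin{equation}\label{eq:block}
\cM_{0I}\cM_{0J}\cM_{IJ}=\cM_{IJ}\cM_{0J}\cM_{0I}.
\end{equation}
Let $F$ act on $E_0$ and spectators, with $\|F\|\le1$, and conjugate it by the right-hand side. After $\cM_{0I}$, it is within $\epsilon_l(P,Q)$ of a contraction that is trivial on $E_0$ and $J$, and so commutes with $\cM_{0J}$. Next, the lines of $I$ cross $J$ one at a time. Suppose that, before the $p$-th of them crosses, the operator is trivial on all but the first $(p-1)l'$ lines of $J$. Once this line has crossed those lines and $l'$ more, the operator is within $\epsilon_{l'}(Q,Q')$ of a contraction that is trivial on it. The remaining crossings of this line then have no effect. Altogether, we end within
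\[
\delta=\epsilon_l(P,Q)+l\,\epsilon_{l'}(Q,Q')
\]
of an operator $F'$ acting only on $J$ and the spectators.

On the left-hand side of~\eqref{eq:block}, $\cM_{IJ}$ commutes with $F$ and $\cM_{0I}$ commutes with $F'$. Therefore $\|\cM_{0J}F\cM_{0J}^{-1}-F'\|\le\delta$, so that $\epsilon_{ll'}(P,Q')\le2\delta$. Choosing first $l$ and then $l'$ large, we obtain $P\prec Q'$.

Since $\cU$ is connected, $P\prec Q_0$ for every $P\in\cU$. An inequality $\epsilon_l(P,Q_0)<1/2$ persists for nearby complex $P$. By~\eqref{eq:submult} and compactness, $\epsilon_L(P,Q_0)\le Cc^L$ on a neighbourhood of $\mathcal K$.

Finally, if $e_{ab}$ are the matrix units of $\End E_0$, then
\[
(\tr_0\cM)(\tr_0\cM^{-1})=\sum_{a,b}\big(\cM e_{ab}\cM^{-1}\big)_{ab}.
\]
Replace each $\cM e_{ab}\cM^{-1}$ by its image under $\mathbb E$. The error in each term is at most $\epsilon_L\|X\|\|X^{-1}\|$, and the sum becomes $\sum_a\mathbb E(\cM e_{aa}\cM^{-1})=1$.
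\end{proof}
If $\cM$ is unitary, then $\tr_0\cM^{-1}=(\tr_0\cM)^*$. In this case the lemma says that $\tr_0\cM$ is unitary up to an exponentially small error.

\section{The lower bound}
\begin{proposition}\label{prop:low}
Let $\Delta,\Delta'\subset\cS$ be closed discs, and let $\epsilon>0$. For infinitely many $L$, there exist $s\in\Delta$, $s'\in\Delta'$ and an eigenvalue $\Lambda$ of $T_L(s')^*T_L(s)$ such that
\[
\frac1L\log|\Lambda|\ge f(s)+f(s')-\epsilon .
\]
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:low}}
The proof has six steps. We fix a large number $Y$, and assume that $L$ is large depending on $Y$. In this subsection, the constants $C$ and those implied by $O(e^{-Y})$ depend only on $n$ and $r$.

\smallskip
\paragraph{\it Step 1: the phase operator.}
Consider the rows
\[
P(y)=(-\ri e^Y,\,e^y)\in\cU,\qquad -Y\le y\le Y.
\]
To the $L$ columns $Q_0$ we add one column $Q$, chosen as follows. Put $\eta=\pi/(2n)$ and
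\[
Q(v)=\big(-\ri e^{\ri(\pi/2-\eta)v},\ e^{-\ri\eta v}\big),\qquad v\in\Omega:=[0,1+\eta/2]+\ri[-1,1].
\]
For $\re v=0$ we have $Q(v)\in\cU$, while for $v=1$ the two components of $Q(v)$ coincide. Let $\cU_0\subset\cU$ be a compact rectangle, in the coordinates $(\log|d|,\log s)$, which contains $Q_0$ and $Q(\ri[-1,1])$. We let $Q$ range over $Q(\Omega)\cup\cU_0$.

For all these $Q$, the matrix $R(P(y),Q)$ is finite and invertible. This is clear on $\cU_0$. For $Q=Q(v)$, look at the four ratios in~\eqref{eq:R}. The ratio $s_2/d_1$ is small and $d_1/d_2$ is large. Moreover, $\arg(s_1/s_2)\in[0,\pi/n)$ and $\arg(s_1/d_2)\in(0,\pi/2]$. Now use~\eqref{eq:W} and~\eqref{eq:K}.

We divide $R(P(y),Q_0)$ by the positive number that makes it unitary, and we divide the matrix $R(P(y),Q)$ of the extra column by $M$. Let $\T(y)$ be the resulting transfer matrix. By Lemma~\ref{lem:inv} it is invertible, and we define
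\[
\Phi(Q)=-\ri\int_{-Y}^Y\T(y)^{-1}\,\partial_y\T(y)\,dy .
\]
The commuting matrices $\T(y)$ are triangular in a common basis. Each diagonal entry $\Lambda(y)$ gives an eigenvalue $\zeta$ of $\Phi(Q)$, with
\begin{equation}\label{eq:zeta}
\re\zeta=\Big[\arg\Lambda(y)\Big]_{-Y}^{Y},\qquad \im\zeta=\log\big|\Lambda(-Y)/\Lambda(Y)\big|,
\end{equation}
where the argument is followed continuously. Let $\mu_L(Q)$ be the smallest real part of an eigenvalue of $\Phi(Q)$. Define $\Phi_L$ and $\mu_L$ in the same way without the extra column. Positive factors do not affect arguments, so
\begin{equation}\label{eq:mu0}
\mu_L(Q_0)=\mu_{L+1}.
\end{equation}

\paragraph{\it Step 2: the ends of the interval.}
At $y=\pm Y$, each of the four ratios in~\eqref{eq:R} is $O(e^{-Y})$ or has inverse $O(e^{-Y})$. Since $K(0)=K(\infty)=M$, there are unitary matrices $U_\pm$, independent of $Q$, such that
\begin{equation}\label{eq:ends}
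M^{-1}R(P(\pm Y),Q)=U_\pm+O(e^{-Y}).
\end{equation}
For the same reason, the derivatives of the left-hand side along $\cU_0$ are $O(e^{-Y})$. The other $L$ columns contribute a unitary factor to the monodromy. By~\eqref{eq:ends} and Lemma~\ref{lem:inv}, all singular values of $\T(\pm Y)$ are $1+O(e^{-Y})$, and hence so are the moduli of its eigenvalues. By~\eqref{eq:zeta}, every eigenvalue of $\Phi(Q)$ satisfies
\begin{equation}\label{eq:thin}
|\im\zeta|\le\varepsilon:=Ce^{-Y}.
\end{equation}

\paragraph{\it Step 3: a column that decouples.}
Write $Q(1)=(q,q)$ and $P(y)=(d,s)$. By~\eqref{eq:Rel}, \eqref{eq:sym} and~\eqref{eq:K},
\[
\sum_{x'}\langle x',a'|R(P(y),Q(1))|a,x\rangle
=\big(W(d/q)W(q/d)\big)_{a,a'}\,\frac{W_{a',x}(s/q)}{W_{a,x}(s/q)}=K(d/q)\,\delta_{a,a'}.
\]
The factor $K(d/q)$ is non-zero and does not depend on $y$. Therefore the covector $\sum_x\langle x|$ on the extra column is a surjective intertwiner from $\Phi(Q(1))$ to $\Phi_L$. Every eigenvalue of $\Phi_L$ is then an eigenvalue of $\Phi(Q(1))$, and
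\begin{equation}\label{eq:mu1}
\mu_L(Q(1))\le\mu_L .
\end{equation}

\paragraph{\it Step 4: moving the column to the unitary locus.}
The matrix $\Phi(Q(v))$ is holomorphic in $v$. It need not be normal, so we do not try to follow individual eigenvalues. Instead, put
\[
H(v)=\min\big\{\re e^{\zeta/\varepsilon}\mid \zeta\text{ is an eigenvalue of }\Phi(Q(v))\big\}.
\]
Then $-H(v)$ is the logarithm of the spectral radius of $\exp(-\exp(\Phi(Q(v))/\varepsilon))$. By Vesentini's theorem~\cite[Section 6.4]{R}, the logarithm of the spectral radius of a holomorphic matrix function is subharmonic. Thus $H$ is continuous and superharmonic on $\Omega$. By~\eqref{eq:thin},
\[
(\cos1)\,e^{\mu_L(Q(v))/\varepsilon}\le H(v)\le e^{\mu_L(Q(v))/\varepsilon},
\]
and in particular $H>0$. Let $v_0$ minimize $H$ on the left side $\ri[-1,1]$ of $\Omega$. The minimum principle gives $H(1)\ge c_nH(v_0)$, where $c_n>0$ is the harmonic measure of this side seen from the point $1$. Taking logarithms, we obtain
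\begin{equation}\label{eq:mu2}
\mu_L(Q(v_0))\le\mu_L(Q(1))+Ce^{-Y}.
\end{equation}

\paragraph{\it Step 5: moving the column inside the unitary locus.}
Join $Q(v_0)$ to $Q_0$ by a segment in $\cU_0$, and denote the derivative along it by a dot. On this segment, the matrices $\T(y)$ are diagonal in a common orthonormal basis. Hence $\mu_L(Q)$ is the smallest eigenvalue of the Hermitian matrix $(\Phi+\Phi^*)/2$.

At a given point of the segment, let $\psi$ be a unit joint eigenvector realizing this minimum, with $\T(y)\psi=\Lambda(y)\psi$. It is also a left eigenvector, so that
\[
\big\langle\psi,(\T^{-1}\partial_y\T)^{\textstyle\cdot}\,\psi\big\rangle
=\frac{\langle\psi,\partial_y\dot\T\psi\rangle}{\Lambda}-\frac{\langle\psi,\dot\T\psi\rangle\,\partial_y\Lambda}{\Lambda^2}
=\partial_y\frac{\langle\psi,\dot\T\psi\rangle}{\Lambda}.
\]
Thus $\langle\psi,\dot\Phi\psi\rangle$ reduces to boundary terms at $y=\pm Y$, which are $O(e^{-Y})$ by Step~2. By the variational principle, the upper right derivative of the continuous function $\mu_L(Q)$ along the segment is at most $Ce^{-Y}$. Therefore
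\[
\mu_L(Q_0)\le\mu_L(Q(v_0))+Ce^{-Y}.
\]
Together with~\eqref{eq:mu0}, \eqref{eq:mu1} and~\eqref{eq:mu2}, this gives $\mu_{L+1}\le\mu_L+Ce^{-Y}$ for all large $L$. Consequently,
\begin{equation}\label{eq:wind}
\limsup_{L\to\infty}\mu_L/L\le Ce^{-Y}.
\end{equation}

\paragraph{\it Step 6: from the winding to the modulus.}
We return to $L$ equal columns and to the unnormalized weights. Let $\psi$ be a unit joint eigenvector of the matrices $T_L(s')^*T_L(s)$ which realizes $\mu_L$, and denote its eigenvalue by $\Lambda(s',s)$. The row $P(y)$ corresponds to $s=e^y$ and $s'=s_*:=\ri e^Y$. Since $\Lambda(s_*,e^y)\ne0$, we have $\Lambda(s_*,s_*)=\|T_L(s_*)\psi\|^2>0$. Put $\lambda_L(s)=\Lambda(s_*,s)/\Lambda(s_*,s_*)^{1/2}$. This function is holomorphic, and by~\eqref{eq:comm} and Lemma~\ref{lem:up},
\begin{equation}\label{eq:fact}
\Lambda(s',s)=\overline{\lambda_L(s')}\,\lambda_L(s),\qquad |\lambda_L(s)|=\|T_L(s)\psi\|\le M^{1/2}e^{Lf(s)}.
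\end{equation}
In the strip $z=y+\ri\phi$, $0\le\phi\le\pi/2$, the function
\[
u_L(z)=f(e^z)-\frac1L\log|\lambda_L(e^z)|+\frac{\log M}{2L}
\]
is therefore non-negative and superharmonic.

We use Lemma~\ref{lem:inv} twice more. First, for $|y|\le Y$ it gives
\[
|\lambda_L(s_*)\lambda_L(e^y)|=(1+o(1))\,e^{L(f(s_*)+f(e^y))}.
\]
By~\eqref{eq:fact}, each of the two factors is then within a bounded factor of its upper bound. In particular, $u_L\to0$ on $[-Y,Y]$. Second, there is a complex neighbourhood of $[-Y,Y]$, independent of $L$, on which $\T(P(z))$ and its inverse have norms at most exponential in $L$. There the functions $L^{-1}\log|\lambda_L(e^z)|$ are harmonic and uniformly bounded.

Hence, along a subsequence, $u_L$ converges together with its first derivatives on the part of a neighbourhood of $[-Y,Y]$ where $\phi\ge0$. The limit $u$ is non-negative and vanishes on $[-Y,Y]$, so $\partial_\phi u\ge0$ on this interval. By the Cauchy--Riemann equations and~\eqref{eq:wind},
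\begin{equation}\label{eq:flux}
\int_{-Y}^Y\partial_\phi u(y)\,dy\le Ce^{-Y}+\int_{-Y}^Y\partial_\phi f(e^{y+\ri\phi})\big|_{\phi=0}\,dy=:\delta(Y).
\end{equation}
We claim that $\delta(Y)\to0$ as $Y\to\infty$. The harmonic function $h_n(e^{y+\ri\phi})$ and its gradient decay exponentially in $|y|$. Its integral over $y\in\R$ is thus affine in $\phi$. The two terms $h_n$ in~\eqref{eq:f} are related by $\phi\mapsto\pi/2-\phi$ and a shift of $y$. So the integral of their sum does not depend on $\phi$, which proves the claim.

Let $\omega$ be the harmonic measure of $\log\Delta$ in the complement of $\log\Delta$ in the strip. By Hopf's lemma, $c_\Delta=\int_{-1}^1\partial_\phi\omega(y)\,dy$ is positive, and it does not depend on $Y$. The minimum principle gives $u_L\ge(\min_{\log\Delta}u_L)\,\omega$. We pass to the limit and compare normal derivatives on $[-1,1]$. By~\eqref{eq:flux}, along our subsequence,
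\[
\limsup_L\ \min_{\log\Delta}u_L\le\delta(Y)/c_\Delta .
\]
The same holds for $\Delta'$. If $Y$ was chosen large enough, the proposition now follows from~\eqref{eq:fact}.\qed

\subsection{Proof of Theorem~\ref{thm:n}}
Put $\cM_L^{a,a'}=T_L^{a,a'}(s')^*\,T_L^{a,a'}(s)$. These are the entries of the monodromy matrix, and $Z^\tau_{L,m}$ is a matrix element of a product of $m$ of them. Hence
\begin{equation}\label{eq:ZM}
Z^{\max}_{L,m}\le\max_{a,a'}\|\cM^{a,a'}_L\|^m\le\kappa^{Lm},
\end{equation}
by Lemma~\ref{lem:up}. This is the upper bound in~(i).

Cutting a rectangle along a line shows that $\widetilde Z_{L,m}=M^{L+m}Z^{\max}_{L,m}$ is submultiplicative in each of $L$ and $m$. Fix $l$ and $m$. Every eigenvalue $\Lambda$ of the transfer matrix satisfies
\[
|\Lambda|^m\le\big\|\big(T_L(s')^*T_L(s)\big)^m\big\|\le\widetilde Z_{L,m}\le C_{l,m}\,\widetilde Z_{l,m}^{\lfloor L/l\rfloor},
\]
where $C_{l,m}$ does not depend on $L,s,s'$. By Proposition~\ref{prop:low}, the continuous function
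\[
(lm)^{-1}\log\widetilde Z_{l,m}-f(s)-f(s')
\]
has a non-negative maximum on every product $\Delta\times\Delta'$ of discs. It is therefore non-negative everywhere, which completes the proof of~(i).

Letting $m\to\infty$ in~\eqref{eq:main} and~\eqref{eq:ZM}, we also obtain
\begin{equation}\label{eq:open}
\max_{a,a'}\|\cM^{a,a'}_L\|\ge M^{-1}\kappa^L.
\end{equation}

For~(ii), let $s'=s$, so that $\|\cM_L^{a,a'}\|=\|T_L^{a,a'}(s)\|^2$. Fixing $a_1=a$, $a_{L+1}=a'$ and $x_{L+1}=x$ exhibits $w_s(a',a;x)\,T_L^{a,a'}(s)$ as a submatrix of $T_{L+1}(s)$. Moreover, $|w_s|^2\ge|t(s/r)t(-\ri rs)|^{n}$ and $1\le\kappa\le M$. By~\eqref{eq:open} and Lemma~\ref{lem:up},
\[
e^{-Cn}\kappa^L\le\|T_L(s)\|^2\le M\kappa^L\qquad(L\ge2).
\]
The transfer matrix is positive semidefinite, so $\|T_L(s)\|^{2m}\le Z^{\rm per}_{L,m}\le M^L\|T_L(s)\|^{2m}$. This proves~(ii).

For~(iii), the transfer matrix is normal, so its spectral radius equals its norm. The upper bound follows from Lemma~\ref{lem:up}. Fix the spins $x,x'$ in the last of $L+1$ columns. The corresponding block of the transfer matrix is
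\[
\sum_{a,a'}\overline{w_{s'}(a',a;x')}\,w_s(a',a;x)\,\cM_L^{a,a'}.
\]
The coefficients form a square matrix with rows $(x,x')$ and columns $(a,a')$. Its determinant is a rational function of $(s,\bar s')$. It is not identically zero, because at $(\bar s',s)=Q_0$ we have $R=1$ and the coefficients form a permutation matrix. Away from the zeros of this determinant, each $\cM_L^{a,a'}$ is a linear combination of the blocks, with coefficients independent of $L$. The lower bound now follows from~\eqref{eq:open}.\qed

\subsection{Proof of Theorem~\ref{thm:3d}}
Since $\log M\le n$, Theorem~\ref{thm:n} reduces the problem to finding the limit of $n^{-1}\log\kappa$. Note that $s'=s$ when $\alpha_3=\theta_1=\pi/2$. The boundary values of $h_n$ show that $h_n(1/\bar\rho)=h_n(\rho)$. For $s'=\ri/s$, this gives
\begin{equation}\label{eq:kap}
\log\kappa=\log M+h_n(\rho_1)+h_n(\rho_2),\qquad \rho_1=s/r,\quad\rho_2=\ri r\bar s.
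\end{equation}
As $n\to\infty$, the functions $h_n/n$ converge uniformly to the bounded harmonic function $h$ that equals $\log\big(\max(1,\rho)/(1+\rho)\big)$ on $\R_{>0}$ and vanishes on $\ri\R_{>0}$. It is given by
\[
h(\rho)=\frac1{2\pi}\im\big(\Li_2(w)-\Li_2(1-w)\big)-\log|1+\rho|,\qquad w=\rho^2.
\]
Indeed, this expression is bounded and harmonic in $\cS$, and its boundary values follow from $\im\Li_2(x\pm\ri0)=\pm\pi\log x$ for $x>1$.

Let $\varphi_0,\varphi_1,\varphi_2$ be the angles of the plane triangle with vertices $0,1,w$, in this order. Put $\ell(\varphi)=-\int_0^\varphi\log(2\sin x)dx$, so that $g(\varphi)=\varphi\log(2\sin\varphi)+2\ell(\varphi)$. The Bloch--Wigner function $\mathsf D(w)=\im\Li_2(w)+\arg(1-w)\log|w|$ satisfies $\mathsf D(w)=-\mathsf D(1-w)=\sum_j\ell(\varphi_j)$; see~\cite{Za}. Hence
\[
\im\big(\Li_2(w)-\Li_2(1-w)\big)=2\sum_j\ell(\varphi_j)+\varphi_0\log|1-w|+\varphi_1\log|w|.
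\]
By the law of sines, $|1-w|=\sin\varphi_0/\sin\varphi_2$ and $|w|=\sin\varphi_1/\sin\varphi_2$. Therefore
\begin{equation}\label{eq:hinf}
h(\rho)=\frac1{2\pi}\sum_{j=0}^2g(\varphi_j)-\frac12\log(2\sin\varphi_0)+\frac12\log|t(\rho)|.
\end{equation}

In our case,
\[
\rho_1^2=e^{\ri\alpha_3}\tan\frac{\theta_1}2\cot\frac{\theta_2}2,\qquad
\rho_2^2=e^{\ri(\pi-\alpha_3)}\tan\frac{\theta_1}2\tan\frac{\theta_2}2 .
\]
Thus $\varphi_0$ equals $\alpha_3$ for $\rho_1$ and $\pi-\alpha_3$ for $\rho_2$. For the other two angles, the law of tangents and Napier's analogies give, up to the order of $\varphi_1$ and $\varphi_2$,
\begin{align*}
\tan\frac{\varphi_1-\varphi_2}2&=\frac{\sin\frac12(\theta_1-\theta_2)}{\sin\frac12(\theta_1+\theta_2)}\cot\frac{\alpha_3}2=\tan\frac{\alpha_1-\alpha_2}2&&\text{for }\rho_1,\\
\tan\frac{\varphi_1-\varphi_2}2&=\frac{\cos\frac12(\theta_1+\theta_2)}{\cos\frac12(\theta_1-\theta_2)}\tan\frac{\alpha_3}2=\cot\frac{\alpha_1+\alpha_2}2&&\text{for }\rho_2.
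\end{align*}
So the angles of the two plane triangles are $\{\alpha_3,\beta_1,\beta_2\}$ and $\{\pi-\alpha_3,\beta_3,\beta_0\}$. Finally, $g(\alpha_3)+g(\pi-\alpha_3)=\pi\log(2\sin\alpha_3)$, $|t(\rho_2)|=|t(-\ri rs)|$ and $n^{-1}\log M\to\log2$. Substituting~\eqref{eq:hinf} into the limit of~\eqref{eq:kap} gives~\eqref{eq:baxter}.\qed

\begin{remark}
The limit~\eqref{eq:baxter} does not depend on periodicity in the third direction. The bound $|Z^\tau_{L,m}|\le\kappa^{Lm}$ survives when each spin is confined to a subset of $G$, since this only inserts orthogonal projections. In particular, we may freeze the layers $0$ and $n-1$. Deleting the interaction between them then changes the partition function by a factor $e^{O(Lm)}$. Conversely, $Z^\tau_{L,m}$ is a sum of $e^{O(Lm)}$ such frozen partition functions. Hence~\eqref{eq:baxter} also holds for the largest modulus of the partition function of a box with fixed spins on all six faces.\hfill$\diamond$
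\end{remark}

\begin{remark}
Fix $s_0\in\cS$, and factorize the dominant eigenvalue of $T_L(s_0)^*T_L(s_0)$ as in~\eqref{eq:fact}. Then $|\lambda_L(s)|e^{-Lf(s)}$ is bounded above on $\cS$ and bounded below at $s_0$, uniformly in $L$. By Jensen's formula, the number of zeros of $\lambda_L$ in any compact subset of $\cS$ stays bounded as $L\to\infty$. The analyticity assumed in the inversion relation method is thus a consequence of Theorem~\ref{thm:n}.\hfill$\diamond$
\end{remark}

\appendix
\section{Proof of Lemma~\ref{lem:mstr}}\label{app}
Put $t=t(\rho)$, $t'=t(\rho')$ and $t''=t(\rho\rho')=(t+t')/(1+tt')$. We may assume that these numbers are generic. Let $u=x+y$, fix $z\in G$, and define
\[
S(e)=\sum_{a\in G}\chi(z,a)\chi(a,u)\,(-t)^{k(a)}\,t'^{\,k(a+e)},\qquad e\in G.
\]
On the left-hand side of~\eqref{eq:mstr}, write the summation index as $x+a$. On the right-hand side, take the term $b_a$ from $V_y(\rho)$ and the term $b_{z+a}$ from $V_x(\rho')$. Using $\chi(a,a)=(-1)^{k(a)}$, we find that the coefficients of $b_z$ on the two sides are
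\[
\chi(z,x)\chi(x,u)\,t''^{\,k(z)}S(u)\qquad\text{and}\qquad\chi(z,x)\chi(x,u)\,t''^{\,k(u)}S(z).
\]

The variables $\delta_i=a_{i-1}+a_i\in\Z/2\Z$ determine $a$, and they are constrained only by $\sum_i\delta_i=0$. In terms of them,
\[
\chi(z,a)\chi(a,u)=\prod_i(-1)^{\delta_i(z_{i-1}+u_i)}.
\]
Choose $p,q$ with $p^2=-t$ and $q^2=t'$, and put $I(e)=\{i\mid e_{i-1}\ne e_i\}$. Imposing the constraint by a sum over $\nu=\pm1$, we obtain
\[
S(e)=\frac12\sum_{\nu=\pm1}\ \prod_i(1+\sigma_ipq)\prod_{i\in I(e)}\frac{q+\sigma_ip}{1+\sigma_ipq},\qquad \sigma_i=\nu(-1)^{z_{i-1}+u_i}.
\]
The values of the last fraction at $\sigma_i=1$ and $\sigma_i=-1$ have product $t''$. We can therefore write it as $\sqrt{t''}\,\gamma^{\sigma_i}$, where $\gamma$ does not depend on $i$. Since $|I(e)|=2k(e)$, it remains to check that
\[
\sum_{i\in I(u)}\sigma_i=\sum_{i\in I(z)}\sigma_i .
\]
With $U_i=(-1)^{u_i}$ and $Z_i=(-1)^{z_i}$, the two sides are
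\[
\frac\nu2\sum_i\big(Z_{i-1}U_i-Z_{i-1}U_{i-1}\big)\qquad\text{and}\qquad\frac\nu2\sum_i\big(Z_{i-1}U_i-Z_iU_i\big),
\]
and they agree by periodicity in $i$.\qed

\end{document}
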